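# Modularity of special cycles on integral models of unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove that the Kudla–Rapoport cycles of any codimension on the Krämer model of a unitary Shimura variety of signature $(n-1,1)$ are the Fourier coefficients of a Hermitian modular form with values in the Chow group. No prime is inverted. The proof restricts a Jacobi series to lines spanned by vectors of prime norm, so that components of special fibers have to be understood only for the simplest special divisors.

## Introduction

This paper proves Kudla's modularity conjecture, in every codimension, in the Chow groups of the integral models of unitary Shimura varieties studied by Kudla and Rapoport [KR].

Fix an imaginary quadratic field $k$ of odd discriminant $-D$, with ring of integers $\mathcal O$, and an integer $n\ge2$. The Krämer model $\mathcal M_n$ is a regular stack over $\mathcal O$. It carries an elliptic curve $A_0$ and a principally polarized abelian scheme $A$, with $\mathcal O$-actions of signatures $(1,0)$ and $(n-1,1)$. For a positive semidefinite $T\in\mathrm{Herm}_r(\mathcal O)$, the $r$-tuples in $\mathrm{Hom}_{\mathcal O}(A_0,A)$ with Gram matrix $T$ form a finite $\mathcal M_n$-stack $\mathcal Z(T)$. Its dimension is often too large, but intersecting $r$ special divisors gives a class $\mathcal C(T)\in\mathrm{CH}^r(\mathcal M_n)$ supported on it.

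Let $\Gamma^{(r)}_0(D)\subset\mathrm{SU}(r,r)(\mathbb Z)$ consist of the block matrices $\gamma=(\gamma_{ij})$ with $\gamma_{21}\equiv0 \pmod D$. Let $\chi(\gamma)$ be the Jacobi symbol of $\det\gamma_{11}\in\mathcal O/\sqrt{-D}\,\mathcal O=\mathbb Z/D\mathbb Z$.

**Theorem 1.** *For every $r\ge1$, the series*
$$\sum_{T\ge0}\mathcal C(T)\,q^T$$
*is a Hermitian modular form of genus $r$, weight $n$, level $\Gamma_0^{(r)}(D)$ and character $\chi^n$, with values in $\mathrm{CH}^r(\mathcal M_n)\otimes\mathbb C$. In particular, the classes $\mathcal C(T)$ span a finite dimensional space.*

The problem goes back to Kudla [Ku2]; a general formulation for models with good reduction is [Ma1, Conjecture 1]. For $r=1$, Theorem 1 is due to Bruinier, Howard, Kudla, Rapoport and Yang [BHKRY], with $n=2$ treated in [HSY]. They also allow Green functions and a toroidal boundary, which I do not consider. On the generic fiber, the case of divisors is due to Liu [Liu] and Hofmann [Hof], following Borcherds [Bo]. Higher codimension on the generic fiber was settled for five fields by Xia [Xia] and in general by Raum [Ra]. For $2\le r\le n-1$, the integral statement appears to be new even after inverting $D$.

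The closest earlier work is the orthogonal analogue, proved by Howard and Madapusi [HM]. Like theirs, the proof here follows W. Zhang [Zh] and Bruinier–Raum [BR]: one shows that each Fourier–Jacobi coefficient is a Jacobi form, and then applies an automatic convergence theorem, which in our case is Raum's. Such a coefficient is a series of divisors on a special cycle, and the difficulty comes from the many vertical divisors on that cycle. In the orthogonal case these are controlled by a theorem of Madapusi [Ma2], who determines the components of the special fibers by reducing to maximal lattices through $p$-Hecke correspondences.

I also reduce to maximal lattices, but the reduction is carried out on the generating series. It leads to a statement with no hypothesis on the cycle. Let $X$ be a connected stack over the smooth locus $\mathcal M_n^\circ$, let $\xi\in\mathrm{CH}(X)$, and let $\Lambda$ be a lattice of homomorphisms $A_0\to A$ defined over $X$. Intersect $\xi$ with the divisor parameterizing homomorphisms $y$ of norm $m$. Write $C(m,\beta)\in\mathrm{CH}(X)$ for the contribution of those $y$ whose orthogonal projection to $\Lambda_{\mathbb Q}$ is $\beta$.

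**Theorem 2.** *For all $X$, $\xi$ and $\Lambda$, the series*
$$\sum_{m,\beta}C(m,\beta)\,q^m e([\beta,z]),\qquad z\in\Lambda\otimes_{\mathbb Z}\mathbb C,$$
*is a Jacobi form of weight $n$, index $\Lambda$, level $\Gamma_0(D)$ and character $\chi^n$.*

The idea is as follows. If $z$ is restricted to the line through a vector $x\in\Lambda$, the series forgets all of $\Lambda$ except $x$. It is then pulled back from the special divisor $\mathcal Z(\langle x,x\rangle)$, and we are free to choose $x$ so that this divisor is as simple as possible.

- If $\ell$ is an odd inert prime, vertical divisors on $\mathcal Z(\ell)$ are torsion away from the exceptional locus. Modularity in its Picard group therefore follows from modularity over $\mathbb C$.
- After replacing $A$ by $A\times A_0^8$, the vectors whose norm is such a prime are Zariski dense in $\Lambda\otimes_{\mathbb Z}\mathbb C$.
- The Taylor coefficients in $z$ are polynomials. Their modularity along a dense set of lines implies their modularity everywhere.
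- The theta decomposition turns this into convergence of the whole series.

The sections are arranged as follows.

- Section 1 recalls the integral models and constructs the cycle classes.
- Section 2 studies the special fibers of $\mathcal Z(\ell)$.
- Section 3 contains what is needed about the Weil representation, in order to keep track of all cusps.
- Sections 4 and 5 prove Theorems 2 and 1.

## Conventions

1. We fix $k\subset\mathbb C$ and set $\delta=\sqrt{-D}$ and $\alpha=(1+\delta)/2$, so that $\mathcal O=\mathbb Z[\alpha]$. We write $e(t)=e^{2\pi it}$ and $q^T=e(\operatorname{tr}T\tau)$.
2. A lattice is a finitely generated projective $\mathcal O$-module. Hermitian forms are linear in the first variable, and duals are taken with respect to the Hermitian form. We set $Q(x)=\langle x,x\rangle$ and $[x,y]=\mathrm{Tr}_{k/\mathbb Q}\langle x,y\rangle$. These extend to a quadratic form and a $\mathbb C$-bilinear form on $\Lambda_{\mathbb C}=\Lambda\otimes_{\mathbb Z}\mathbb C$.
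3. Stacks are Deligne–Mumford and, except for the Hom stacks $\mathcal Z_M$ below, of finite type over $\mathcal O$. Chow groups have rational coefficients. For their intersection theory, see [Fu, Chapters 6 and 20] and [Vi].
4. A **local divisor** on $Y$ is a finite unramified map $Z\to Y$ which, étale locally on $Y$, is a disjoint union of effective Cartier divisors. It has a normal bundle and refined Gysin maps. The sum of the local branches is a Cartier divisor, whose line bundle is denoted $\mathscr O(Z)$.
5. A formal series with coefficients in a vector space is said to converge, or to satisfy a transformation law, if it does so after applying any linear functional.

## 1. Special cycles on the Krämer model

### 1.1. Background on the integral models

**1.1.1.** For an $\mathcal O$-scheme $S$, an $S$-point of $\mathcal M_n$ is a triple $(A_0,A,\mathcal F)$, where:

- $A_0$ is an elliptic curve with an $\mathcal O$-action, which induces the structure map on $\operatorname{Lie}A_0$.
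- $A$ is an abelian scheme of dimension $n$ with an $\mathcal O$-action and a principal polarization whose Rosati involution induces conjugation on $\mathcal O$.
- $\mathcal F\subset\operatorname{Lie}A$ is an $\mathcal O$-stable subbundle of rank $n-1$. The action is by the structure map on $\mathcal F$ and by its conjugate on the quotient.

In $\mathcal O\otimes_{\mathbb Z}\mathscr O_S$, set $\epsilon=\alpha\otimes1-1\otimes\alpha$ and $\epsilon'=\alpha\otimes1-1\otimes\bar\alpha$. Let $\mathcal M_n^\circ\subset\mathcal M_n$ be the open locus where $\epsilon$ is nonzero on $\operatorname{Lie}A$. On it, we have $\mathcal F=\ker\epsilon$.

For connected $S$, the module $V(S)=\mathrm{Hom}_{\mathcal O}(A_0,A)$ has the positive definite Hermitian form $\langle x,y\rangle=y^\dagger x\in\mathcal O$, where $y^\dagger$ is the adjoint for the polarizations.

**Proposition 1.1.2.**

1. *$\mathcal M_n$ is regular of dimension $n$ and flat over $\mathcal O$, and $\mathcal M_n^\circ$ is smooth over $\mathcal O$.*
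2. *The reduced complement $\mathrm{Exc}$ of $\mathcal M_n^\circ$ is a Cartier divisor. It has a finite étale cover by a finite disjoint union of projective spaces $E_s\simeq\mathbb P^{n-1}$ over finite fields.*
3. *On $E_s$, the pair $(A_0,A)$ is constant and $\mathscr O(\mathrm{Exc})$ restricts to $\mathscr O(-2)$. The lattice $L_s$ of $\mathcal O$-linear homomorphisms $A_0\to A$ at a geometric point of $E_s$ is self-dual of rank $n$.*

*Proof.* See [Pa], [Kr] and [BHKRY, §2]. For the last two claims, see also [BHKRY, Theorem C]. ∎

We enlarge the finite fields so that all of $L_s$ is defined over $E_s$.

**1.1.3.** At a complex point, $L=\mathrm{Hom}_{\mathcal O}(H_1(A_0,\mathbb Z),H_1(A,\mathbb Z))$ is a self-dual lattice of signature $(n-1,1)$. The component of $\mathcal M_n(\mathbb C)$ through this point is a quotient of the ball $\mathbb B$ of negative lines in $L_{\mathbb R}$. A vector $y\in L$ is a homomorphism precisely along the locus $\mathbb B_y$ of lines orthogonal to $y$.

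The completions $\widehat L$ form an étale local system on the generic fiber. Their isometry class is therefore constant on each connected component of $\mathcal M_n$.

**Definition 1.1.4.** For a lattice $M$, let $\mathcal Z_M\to\mathcal M_n$ be the unramified stack $\underline{\mathrm{Hom}}_{\mathcal O}(M\otimes_{\mathcal O}A_0,A)$. It parameterizes $\mathcal O$-linear maps $M\to V(S)$. For a Hermitian form $T$ on $M_{\mathbb Q}$, let $\mathcal Z(M,T)$ be the open and closed locus where the form on $V(S)$ pulls back to $T$.

The stack $\mathcal Z(M,T)$ is finite over $\mathcal M_n$. It is empty unless $T$ is positive semidefinite and $\mathcal O$-valued on $M$. We write $\mathcal Z(T)=\mathcal Z(\mathcal O^r,T)$.

### 1.2. Deformation theory of special divisors

This subsection is Howard's argument from [Ho1, Ho2], in the global form that I need.

**Construction 1.2.1.** Let $H=H_1^{\mathrm{dR}}(A)$, and let $\mathrm{Fil}(A)\subset H$ be the kernel of the map to $\operatorname{Lie}A$. The sheaf $H$ is locally free over $\mathcal O\otimes\mathscr O_{\mathcal M_n}$. Hence $\epsilon H=\ker\epsilon'$ and $\epsilon'H=\ker\epsilon$ are subbundles of rank $n$. For the polarization pairing, $\mathrm{Fil}(A)$ is Lagrangian and the adjoint of $\epsilon$ is $-\epsilon'$. So $\epsilon H$ is also Lagrangian.

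Let $\widetilde{\mathcal F}\subset H$ be the preimage of $\mathcal F$. It has corank one and contains $\epsilon'H$. Therefore $\epsilon\widetilde{\mathcal F}$ is a subbundle of rank $n-1$, and it lies in both $\mathrm{Fil}(A)$ and $\epsilon H$. It follows that
$$\mathcal L=(\epsilon\widetilde{\mathcal F})^\perp/\mathrm{Fil}(A)$$
is a line subbundle of $\operatorname{Lie}A$ containing $\epsilon\operatorname{Lie}A$. Set
$$\mathcal N=\underline{\mathrm{Hom}}(\mathrm{Fil}(A_0),\mathcal L).$$

On $\mathcal M_n^\circ$, we have $\mathcal L=\epsilon\operatorname{Lie}A\simeq\operatorname{Lie}A/\mathcal F$. There, $\mathcal N$ is the inverse of the bundle $\boldsymbol\omega$ of [BHKRY, §2], which pulls back to the tautological bundle on $\mathbb B$.

**Lemma 1.2.2.** *Let $\mathfrak a$ be a lattice of rank one, and let $m$ be a positive definite form on it. Then $\mathcal Z(\mathfrak a,m)$ is a local divisor on $\mathcal M_n$. Its normal bundle is $\mathcal N$, up to a torsion line bundle.*

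*Proof.* Étale locally, $\mathcal Z(\mathfrak a,m)$ is a disjoint union of closed subschemes. Let $Z$ be one of them, with ideal $I$ and universal homomorphism $x$. Let $\widetilde Z$ be defined by $I^2$.

By Grothendieck–Messing theory, $x$ induces an $\mathcal O$-linear map $H_1^{\mathrm{dR}}(\mathfrak a\otimes A_0)\to H$ over $\widetilde Z$. The resulting map $\mathrm{Fil}(\mathfrak a\otimes A_0)\to\operatorname{Lie}A$ is the obstruction to lifting $x$, so its zero scheme is $Z$. Since $\mathrm{Fil}(\mathfrak a\otimes A_0)$ is the image of $\epsilon$, the obstruction takes values in $\mathcal L$. It is therefore a section of a line bundle $\mathcal N'$, which differs from $\mathcal N$ by an element of the finite group $\operatorname{Pic}(\mathcal O)$.

This gives a surjection $\mathcal N'^{-1}|_Z\to I/I^2$, so $I$ is locally principal. By flatness and 1.1.3, $I$ is nonzero at every generic point. Hence $Z$ is a Cartier divisor and the surjection is an isomorphism. ∎

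### 1.3. Cycle classes

For $X\to\mathcal M_n$, write $\mathcal Z_{M,X}$ for the base change of $\mathcal Z_M$, and set $\mathrm{CH}(\mathcal Z_{M,X})=\prod_T\mathrm{CH}(\mathcal Z(M,T)_X)$. An unramified map $W\to X$ has a normal cone, and so a Segre class $s(W,X)\in\mathrm{CH}(W)$.

**Proposition 1.3.1.** *For $M$ of rank $r$, there are homomorphisms $\mathsf z_M:\mathrm{CH}(X)\to\mathrm{CH}(\mathcal Z_{M,X})$ with the following properties.*

1. *They commute with proper pushforward, flat pullback and Gysin maps.*
2. *For integral $X$,*
$$\mathsf z_M[X]=\big\{(1+c_1(\mathcal N))^r\cap s(\mathcal Z_{M,X},X)\big\}_{\dim X-r}.\tag{1.1}$$
3. *$\mathsf z_{M\oplus M'}=\mathsf z_M\circ\mathsf z_{M'}$.*

*Proof.* In rank one, use the Gysin maps of the local divisors in Lemma 1.2.2. On the locus of the zero homomorphism, use $c_1(\mathcal N)$. In general, write $M=\bigoplus\mathfrak a_i$ and compose the maps $\mathsf z_{\mathfrak a_i}$. Then (1) holds. It is enough to prove (2), since independence of the decomposition and (3) follow from it.

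By [Ry], each $\mathcal Z(\mathfrak a_i,m_i)$ is a closed substack of a stack that is étale over $\mathcal M_n$. There it is the zero scheme of a section of a line bundle whose restriction is $\mathcal N$, up to torsion. For $m_i=0$, take the zero section of $\mathcal N$ on $\mathcal M_n$ itself.

Normal cones are unchanged by étale maps. So our composition, applied to $[X]$, is the localized top Chern class of the direct sum of these $r$ sections. That class is given by (1.1); see [Fu, §14.1]. ∎

**Definition 1.3.2.** Let $\mathcal C(M,T)\in\mathrm{CH}^r(\mathcal M_n)$ be the pushforward of the $T$-component of $\mathsf z_M[\mathcal M_n]$. Set $\mathcal C(T)=\mathcal C(\mathcal O^r,T)$.

Thus $\mathcal C(T)$ is the part of $\mathcal Z(T_{11})\cdots\mathcal Z(T_{rr})$ supported on $\mathcal Z(T)$, with $\mathcal N$ standing in for $\mathcal Z(0)$. On the generic fiber, (1.1) gives Kudla's class $c_1(\boldsymbol\omega^{-1})^{r-\operatorname{rank}T}\cap[\mathcal Z(T)]$.

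**Remark 1.3.3.** By (1.1), the map $\mathsf z_M$ depends only on $r$, the $X$-stack $\mathcal Z_{M,X}$ and the line bundle $\mathcal N|_X$. I will use this repeatedly. In particular, $\mathcal C(M,T)$ depends only on the isometry class of $(M,T)$. This is the global form of the linear invariance of [Ho2].

**Remark 1.3.4.** Let $f:Z\to Y$ be a local divisor, let $X\to Y$ be any map, and let $\xi\in\mathrm{CH}(X)$. Then
$$f_*f^!\xi=c_1(\mathscr O(Z))\cap\xi.$$
To check this, we may take $X$ normal and integral, and $\xi=[X]$. Then $Z_X$ is the disjoint union of a local divisor $W$ and a finite étale cover $W'$. The pullback of $\mathscr O(Z)$ is the product of $\mathscr O(W)$ and the norm from $W'$ of the normal bundle of $f$. This gives the formula.

## 2. Special divisors of prime norm

Fix $N\ge4$ and an odd prime $\ell$ that is inert in $k$. Let $\mathcal Y$ be a connected component of the restriction of $\mathcal Z(\ell)$ to $\mathcal M_N^\circ$, and let $x\in V(\mathcal Y)$ be the universal homomorphism. The lattice $\mathcal Ox$ is maximal. As for maximal lattices in [Ma2], the components of the special fibers can then be read off from a compactification.

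### 2.1. Local structure

**Lemma 2.1.1.** *Outside finitely many closed points, $\mathcal Y$ is smooth over $\mathcal O$ of relative dimension $N-2$. It is normal and flat over $\mathcal O$.*

*Proof.* The second claim follows from the first, because $\mathcal Y$ is Cohen–Macaulay. The generic fiber is smooth by 1.1.3.

In characteristic $p\ne\ell$, the norm of $x$ is a unit. So $x$ splits $A[p^\infty]$ as an orthogonal product $A_0[p^\infty]\times\mathcal G$, compatibly with deformations. By the Serre–Tate theorem, deforming a point of $\mathcal Y$ amounts to deforming $\mathcal G$ with its action, its principal polarization and Krämer's condition in dimension $N-1$. The operator $\epsilon$ is nonzero on $\operatorname{Lie}\mathcal G$. This problem is therefore governed by the smooth part of the local model, exactly as for $\mathcal M^\circ_{N-1}$.

Now take a geometric point of characteristic $\ell$. Let $\mathbf D=\mathbf D_0\oplus\mathbf D_1$ be the covariant Dieudonné module of $A$, where $\mathcal O$ acts on $\mathbf D_0$ through the structure map. Write $\mathsf F$ and $\mathsf V$ for its operators. By the signature condition:

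- $\mathsf V\mathbf D_0/\ell\mathbf D_1$ is a hyperplane in $\mathbf D_1/\ell\mathbf D_1$;
- $\mathsf V\mathbf D_1/\ell\mathbf D_0$ and $\mathsf F\mathbf D_1/\ell\mathbf D_0$ are lines.

The Dieudonné module of $A_0$ has a graded basis $e_0,e_1$ such that $\mathsf Fe_0$ and $\mathsf Ve_0$ are unit multiples of $e_1$. Put $u_i=x(e_i)$.

First order deformations in the special fiber of $\mathcal M_N$ correspond to lifts of the hyperplane. The homomorphism $x$ deforms exactly when the lift contains the image of $u_1$. This is a nontrivial linear condition unless $u_1\in\ell\mathbf D_1$.

Suppose that $u_1\in\ell\mathbf D_1$. Then $u_0\in\mathsf F\mathbf D_1\cap\mathsf V\mathbf D_1$. We have $u_0\notin\ell\mathbf D_0$, since otherwise $x/\ell$ would be a homomorphism of norm $1/\ell$. The two lines therefore coincide, so $\mathsf F\mathbf D_1=\mathsf V\mathbf D_1$. By duality, $\mathsf F\mathbf D_0=\mathsf V\mathbf D_0$. Hence $A$ is superspecial, and there are only finitely many such points. ∎

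### 2.2. Irreducibility of the special fibers

Let $F$ be the algebraic closure of $k$ in the function field of $\mathcal Y$. By normality, $\mathcal Y$ is a stack over $\mathcal O_F$.

**Proposition 2.2.1.** *Every nonempty fiber of $\mathcal Y\to\operatorname{Spec}\mathcal O_F$ is irreducible.*

*Proof.* Let $\mathsf A_N^*$ be the minimal compactification over $\mathcal O$ of the coarse moduli space of principally polarized abelian varieties [FC, Theorem V.2.3]. The coarse space $Y$ of $\mathcal Y$ is quasi-finite over it. Let $Y^*$ be the normalization, in the function field of $Y$, of the closure of the image. It is normal and projective over $\mathcal O_F$, it contains $Y$ as an open subscheme, and its fibers are connected.

I claim that $Y^*\smallsetminus Y$ meets each closed fiber in a finite set. A closed point $y$ of this complement is the specialization of a point of $\mathcal Y$ over a number field. After a finite extension, $A_0$ has good reduction there and $A$ has semistable reduction.

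If $A$ has good reduction, the point extends to $\mathcal Z(\ell)$. Since $y\notin Y$, its reduction lies over $\mathrm{Exc}$, which has finite image in $\mathsf A_N^*$.

Otherwise, the image of $y$ in $\mathsf A_N^*$ is the reduction of the abelian part $B$ of the Raynaud extension. The character group of the toric part is a nonzero $\mathcal O$-lattice. So the toric part has signature $(t,t)$ with $t\ge1$. This forces $t=1$, and $B$ has signature $(N-2,0)$. In characteristic zero there are only finitely many such principally polarized $B$, since they correspond to positive definite self-dual lattices of rank $N-2$. As $Y^*\to\mathsf A^*_N$ is finite, the claim follows.

Fix a prime $\mathfrak q$ of $\mathcal O_F$. Let $\Sigma\subset Y^*_{\mathfrak q}$ be the finite set of points that lie outside $Y$ or below a nonsmooth point of $\mathcal Y$. At a point of $\Sigma$, the completed local ring of $Y^*$ is a domain of dimension $N-1\ge3$, and the fiber is cut out by one equation. By Grothendieck's connectedness theorem [SGA2, XIII, 2.1], the punctured spectrum of the fiber at that point is connected.

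Hence $Y^*_{\mathfrak q}\smallsetminus\Sigma$ is connected. It is homeomorphic to a stack that is smooth over a field, so it is irreducible. It is also dense in the fiber. ∎

**Corollary 2.2.2.** *The map $\operatorname{Pic}(\mathcal Y)_{\mathbb Q}\to\operatorname{Pic}(\mathcal Y_{\mathbb C})_{\mathbb Q}$ is injective.*

*Proof.* Extension of the ground field has torsion kernel on Picard groups. So it suffices to consider a line bundle that is trivial on $\mathcal Y_k$. Such a bundle comes from a vertical divisor. By Proposition 2.2.1 and the finiteness of the class group of $F$, a multiple of that divisor is principal. ∎

## 3. The Weil representation

Raum's theorem concerns vector valued forms for the full modular group. We therefore need a candidate for the expansion of our series at every cusp. This section shows that the classes $\mathcal C(M,T)$ suffice.

### 3.1. Notation

**3.1.1.** Let $G=\mathrm U(r,r)$, with Siegel parabolic $P$ generated by
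$$\mathbf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \mathbf m(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix}.$$
We embed $\mathrm{SL}_2$ in $G$ using the coordinates $1$ and $r+1$. For functions on the Hermitian upper half space, set
$$(f|_n\gamma)(\tau)=\det(\gamma_{21}\tau+\gamma_{22})^{-n}f(\gamma\tau).$$

Let $\psi$ be the character of $\mathbb A_f$ with kernel $\widehat{\mathbb Z}$ such that $\psi(t)=e(-t)$ for $t\in\mathbb Q$. Fix a Hecke character $\mu$ of $k$ that extends the quadratic character of $k/\mathbb Q$ and has $\mu_\infty(z)=\bar z/|z|$.

**3.1.2.** Let $U$ be a Hermitian space of dimension $n$. For a row vector $x\in U(\mathbb A_f)^r$, put $T(x)_{ij}=\langle x_j,x_i\rangle$. Then $T(xa)=a^*T(x)a$. The Weil representation $\omega$ of $G(\mathbb A_f)$ on Schwartz functions on $U(\mathbb A_f)^r$ satisfies [Ku1]
$$\omega(\mathbf n(b))\varphi(x)=\psi(\operatorname{tr}bT(x))\varphi(x),\qquad\omega(\mathbf m(a))\varphi(x)=\mu(\det a)^n|\det a|_k^{n/2}\varphi(xa).$$
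The subgroup $\mathrm{SL}_2$ acts on the variable $x_1$ only. Its Weyl element acts by a multiple of the Fourier transform for $\psi([\ ,\ ])$. Orthogonal sums of spaces correspond to tensor products of representations.

**3.1.3.** If $U$ is positive definite, then $\theta(\tau;\varphi)=\sum_{x\in U^r}\varphi(x)q^{T(x)}$ satisfies
$$\theta(\omega(\gamma)\varphi)|_n\gamma=\theta(\varphi)\qquad(\gamma\in G(\mathbb Q)).$$

For $r=1$, we will consider the following law for a family of functions $\Phi(\tau,z;\varphi)$. Here $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(c,d)$.
$$\Phi\Big(\gamma\tau,\frac z{c\tau+d};\omega(\gamma)\varphi\Big)=(c\tau+d)^n\,e\Big(\frac{cQ(z)}{c\tau+d}\Big)\,\Phi(\tau,z;\varphi).\tag{$J_n$}$$
It holds for the theta functions $\theta(\tau,z;\varphi)=\sum_{y\in U}\varphi(y)q^{Q(y)}e([y,z])$ of a positive definite $U$.

### 3.2. Elementary functions

Let $L\subset U$ be a self-dual lattice.

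**Definition 3.2.1.** For a lattice $M\subset k^r$ of rank $r$, let $\varphi_M$ be the characteristic function of $\{x:xM\subset\widehat L\}$. A Schwartz function is **elementary** if it has the form
$$\varphi(x)=t\,\psi(\operatorname{tr}bT(x))\,\varphi_M(x),\qquad t\in\mathbb C^\times,\quad b\in\mathrm{Herm}_r(k).$$
We call $(t,b,M)$ parameters for $\varphi$. Write $\varphi_0=\varphi_{\mathcal O^r}$.

**Lemma 3.2.2.**

1. *An elementary function determines $t$, $M$, and the values $\psi(\operatorname{tr}bT)$ for all $T$ that are $\mathcal O$-valued on $M$.*
2. *The set of elementary functions is stable under $G(\mathbb A_f)$.*

*Proof.* (1) The value at $0$ gives $t$, and the support gives $M$. For each prime $p$, choose $x,y\in L_p$ with $\langle x,y\rangle=\alpha$. As $\operatorname{Tr}\alpha=1$, one of $x$, $y$, $x+y$ has unit norm. The maps from $M_p$ to the line spanned by that vector already have Gram matrices that span, over $\mathbb Z_p$, all integral Hermitian forms on $M_p$. This proves (1).

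(2) The elementary functions form the set $\mathbb C^\times\omega(P(\mathbb A_f))\varphi_0$. Let $K_p\subset G(\mathbb Q_p)$ be the stabilizer of the line $\mathbb C\varphi_0$. It contains $G(\mathbb Z_p)$ for almost all $p$. So it is enough to prove $G(\mathbb Q_p)=BK_p$, where $B\subset P(\mathbb Q_p)$ is a Borel subgroup for which our $\mathrm{SL}_2$ belongs to a simple root.

We first check that $P'=B(P'\cap K_p)$ for the parabolic $P'\supset B$ attached to each simple root. For roots in the Levi factor of $P$, this holds because $K_p$ contains $\mathbf m(\mathrm{GL}_r(\mathcal O_p))$.

For the remaining root, we need $P'\cap K_p$ to be transitive on $\mathbb P^1(\mathbb Q_p)$. The Fourier transform of $1_{L_p}$ is a multiple of $1_{\delta^{-1}L_p}$. Hence $K_p$ contains:

- the upper unipotent elements of $\mathrm{SL}_2$ with entry in $\mathbb Z_p$;
- the lower unipotent elements with entry in $D\mathbb Z_p$;
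- the product of the Weyl element with a diagonal element of $\mathrm U(1,1)$.

Since $p^2\nmid D$, the first two groups move $0$ and $\infty$ through all of $\mathbb P^1(\mathbb Q_p)$. The last element exchanges $0$ and $\infty$.

It follows that $BK_p=P'K_p$ for every $P'$. The groups $P'$ generate $G(\mathbb Q_p)$, so $BK_p=G(\mathbb Q_p)$. ∎

**Lemma 3.2.3.** *For $\gamma\in\Gamma_0^{(r)}(D)$, we have $\omega(\gamma)\varphi_0=\chi(\gamma)^n\varphi_0$.*

*Proof.* The function $\varphi_0$ is fixed by $\mathbf n(b)$ for $b\in\mathrm{Herm}_r(\mathcal O_p)$. By Fourier transform, it is fixed by the opposite unipotent $\mathbf n^-(b)$ for $b\in D\,\mathrm{Herm}_r(\mathcal O_p)$. If $p\nmid D$, these elements generate $\mathrm{SU}(r,r)(\mathbb Z_p)$.

If $p\mid D$, write
$$\gamma=\mathbf n^-(\gamma_{21}\gamma_{11}^{-1})\,\mathbf m(\gamma_{11})\,\mathbf n(\gamma_{11}^{-1}\gamma_{12}).$$
Since $\det\gamma=1$, we have $\det\gamma_{11}\in\mathbb Z_p^\times$. On this group, $\mu$ is the Legendre symbol. Take the product over $p\mid D$. ∎

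## 4. Jacobi series of special divisors

Fix a connected component $\mathcal S$ of $\mathcal M_n^\circ$, with lattice $L$ as in 1.1.3. In this section $r=1$, so an elementary function has parameters $(t,b,\mathfrak a)$ with $\mathfrak a$ a fractional ideal.

### 4.1. The statement, and the case of prime norm

**Construction 4.1.1.** Let $X\to\mathcal S$ be connected, let $\xi\in\mathrm{CH}(X)$, and let $\Lambda\subset V(X)$ be an $\mathcal O$-submodule. A point of $\mathcal Z_{\mathfrak a,X}$ is a vector $y\in\mathfrak a^{-1}V$. Its norm $m=Q(y)$ and its orthogonal projection $\beta\in\mathfrak a^{-1}\Lambda^\vee$ are locally constant, and $m\ge Q(\beta)$.

Let $C_{\mathfrak a}(m,\beta)\in\mathrm{CH}(X)$ be the pushforward of the $(m,\beta)$-component of $\mathsf z_{\mathfrak a}\xi$. For elementary $\varphi$, define the formal series
$$\Phi_\Lambda(\tau,z;\varphi)=t\sum_{m,\beta}\psi(bm)\,C_{\mathfrak a}(m,\beta)\,q^me([\beta,z]),\qquad z\in\Lambda_{\mathbb C}.$$
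It is well defined by Lemma 3.2.2. For each $m$, only finitely many $\beta$ occur.

**Proposition 4.1.2.** *The series $\Phi_\Lambda(\tau,z;\varphi)$ converge absolutely and locally uniformly, and satisfy $(J_n)$.*

Theorem 2 follows from this and Lemma 3.2.3, by taking $\varphi=\varphi_0$. Holomorphy at all cusps comes from the inequality $m\ge Q(\beta)$.

**Lemma 4.1.3.** *Suppose that $n\ge4$ and $\Lambda=\mathcal Ox$, where $Q(x)=\ell$ is an odd inert prime. Then Proposition 4.1.2 holds.*

*Proof.* The vector $x$ defines a map $X\to\mathcal Y$, with $\mathcal Y$ as in Section 2. Consider the $(m,\beta)$-component $W$ of $\mathcal Z_{\mathfrak a,\mathcal Y}$.

If $m>Q(\beta)$, then $y\notin kx$. So $W$ is locally cut out by one equation, which is nonzero on the generic fiber by 1.1.3. Since $\mathcal Y$ is normal and flat, $W$ is a local divisor. Set $\mathcal D_{\mathfrak a}(m,\beta)=\mathscr O(W)$.

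If $m=Q(\beta)$, then $y=\beta$. No integral lattice in $kx$ strictly contains $\mathcal Ox$, because $\ell$ is inert. Therefore $W=\mathcal Y$ when $\beta\in\mathfrak a^{-1}x$, and $W$ is empty otherwise. Set $\mathcal D_{\mathfrak a}(m,\beta)=\mathcal N$ in the first case, and take the trivial bundle in the second.

By Remarks 1.3.3 and 1.3.4,
$$C_{\mathfrak a}(m,\beta)=c_1(\mathcal D_{\mathfrak a}(m,\beta))\cap\xi.$$
So it suffices to treat the series with coefficients $\mathcal D_{\mathfrak a}(m,\beta)\in\operatorname{Pic}(\mathcal Y)_{\mathbb Q}$. By Corollary 2.2.2, we may do this on finite covers of the components of $\mathcal Y_{\mathbb C}$.

We can take such a cover to be $\Gamma'\backslash\mathbb B_x$, where $\Gamma'$ is a sufficiently small neat congruence subgroup of the unitary group of $U'=x^\perp$. For a $\Gamma'$-invariant Schwartz function $\varphi'$ on $U'(\mathbb A_f)$, put
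$$Z(\tau;\varphi')=\varphi'(0)[\boldsymbol\omega^{-1}]+\sum_{m>0}\Big[\sum_{y\in U',\,Q(y)=m}\varphi'(y)\,(\mathbb B_x\cap\mathbb B_y)\Big]q^m .$$
This has coefficients in $\operatorname{Pic}(\Gamma'\backslash\mathbb B_x)\otimes\mathbb C$. The modularity of special divisors in characteristic zero ([Bo], [Liu, Theorem 3.5], [Hof]) says that it converges, and that
$$Z(\omega(\gamma)\varphi')|_{n-1}\gamma=Z(\varphi')\qquad(\gamma\in\mathrm{SL}_2(\mathbb Z)).$$

Write $\varphi=\sum_i\varphi_i\otimes\varphi'_i$ for the decomposition $kx\oplus U'$. On $\Gamma'\backslash\mathbb B_x$, our series is $\sum_i\theta(\tau,z;\varphi_i)Z(\tau;\varphi_i')$. This converges and satisfies $(J_n)$. ∎

### 4.2. Restriction to lines

Call a vector **good** if its norm is an odd inert prime.

**Lemma 4.2.1.** *Let $\Lambda$ be a positive definite integral lattice, and give $\mathcal O^8$ its standard form. Then the good vectors of $\Lambda\oplus\mathcal O^8$ are Zariski dense in $(\Lambda\oplus\mathcal O^8)_{\mathbb C}$.*

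*Proof.* Fix $\lambda\in\Lambda$ and $v\in\mathbb Z^8$. For $u\in\mathbb Z^8$, the vector $(\lambda,u+\delta v)$ has norm $|u|^2+m_0$, where $m_0=Q(\lambda)+D|v|^2$.

By Jacobi's formula, a positive integer $m$ is a sum of eight squares in $\gg m^3$ ways. By the prime number theorem in arithmetic progressions, there are therefore $\gg R^8/\log R$ vectors $u$ with $|u|\le R$ that give a good vector. A nonzero polynomial vanishes at only $O(R^7)$ integer points of this ball.

So the Zariski closure of the good vectors contains $(\lambda,u+\delta v)$ for all $\lambda,u,v$. These points form a subgroup of finite index, which is Zariski dense. ∎

**Lemma 4.2.2.** *Suppose that $n\ge4$ and that the good vectors of $\Lambda$ are Zariski dense in $\Lambda_{\mathbb C}$. Then Proposition 4.1.2 holds.*

*Proof.* Apply a linear functional, so that all coefficients are complex numbers. We use the Taylor development of Jacobi forms, as in [EZ, §3].

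*Taylor coefficients.* Let $E_2=1-24q-\cdots$ be the quasimodular Eisenstein series. Expand
$$\exp\big(\tfrac{\pi^2}3E_2(\tau)Q(z)\big)\,\Phi_\Lambda(\tau,z;\varphi)=\sum_{j\ge0}F_j(\tau,z;\varphi).\tag{4.1}$$
Here $F_j$ is a homogeneous polynomial of degree $j$ in $z$, whose coefficients are formal power series in a fractional power of $q$. We have
$$E_2(\gamma\tau)=(c\tau+d)^2E_2(\tau)+\tfrac{6c}{\pi i}(c\tau+d).$$
So for convergent series, $(J_n)$ is equivalent to
$$F_j(\gamma\tau,z;\omega(\gamma)\varphi)=(c\tau+d)^{n+j}F_j(\tau,z;\varphi)\qquad\text{for all }j.\tag{4.2}$$

Let $x\in\Lambda$ be good. The number $[\beta,x]$ depends only on the projection of $\beta$ to $kx$. Hence, for $w\in\mathbb C$,
$$\Phi_\Lambda(\tau,x\otimes w;\varphi)=\Phi_{\mathcal Ox}(\tau,x\otimes w;\varphi).$$
By Lemma 4.1.3, the series $F_j(\tau,x;\varphi)$ converges on the upper half plane, and (4.2) holds at $z=x$.

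By density, evaluations at good vectors span the dual of the space of homogeneous polynomials of degree $j$. Therefore every coefficient of $F_j$ converges, and (4.2) holds for all $z$. Dividing by the exponential in (4.1), we see that every Taylor coefficient of $\Phi_\Lambda$ at $z=0$ converges on the upper half plane.

*Convergence.* The parameter $b$ only translates $\tau$, so we may assume $b=0$. For $\lambda\in\mathfrak a^{-1}\Lambda$, the map $y\mapsto y+\lambda$ is an automorphism of $\mathcal Z_{\mathfrak a,X}$ over $X$. By Remark 1.3.3, $C_{\mathfrak a}(m,\beta)$ depends only on $m-Q(\beta)$ and on the class of $\beta$ modulo $\mathfrak a^{-1}\Lambda$. Thus
$$\Phi_\Lambda=\sum_{\nu\in\mathfrak a^{-1}\Lambda^\vee/\mathfrak a^{-1}\Lambda}h_\nu(\tau)\,\theta_\nu(\tau,z),\qquad\theta_\nu=\sum_{\beta\in\nu}q^{Q(\beta)}e([\beta,z]).$$
The $h_\nu$ are formal power series in a variable $q_1$, which we take to be a sufficiently high root of $q$.

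Fix a point $\tau_0$. The functions $\theta_\nu(\tau_0,\cdot)$ are nonzero and have disjoint Fourier supports, so they are linearly independent. We can therefore choose Taylor coefficients in $z$ of the $\theta_\nu$ that form a square matrix $\Theta(\tau)$ with $\det\Theta(\tau_0)\ne0$.

The entries of $\Theta$ are holomorphic on the disc $|q_1|<1$. So are the entries of $\Theta\cdot(h_\nu)$, because they are Taylor coefficients of $\Phi_\Lambda$. By Cramer's rule, each $h_\nu$ is the expansion at $0$ of a meromorphic function on the disc with no pole at the image of $\tau_0$.

This function is determined by its expansion, and $\tau_0$ is arbitrary. So it is holomorphic on the whole disc, and $h_\nu$ converges there. Hence $\Phi_\Lambda$ converges absolutely and locally uniformly. Now (4.2) gives $(J_n)$. ∎

*Proof of Proposition 4.1.2.* We use a version of Borcherds's embedding trick. Consider
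$$\mathcal M_n^\circ\to\mathcal M_{n+8}^\circ,\qquad(A_0,A)\mapsto(A_0,A\times A_0^8).$$
This map preserves $\mathcal N$. It replaces $L$ by $L\oplus\mathcal O^8$ and $V$ by $V\oplus\mathcal O^8$. By Lemmas 4.2.1 and 4.2.2, the proposition holds for $X\to\mathcal M^\circ_{n+8}$ and the lattice $\Lambda\oplus\mathcal O^8$.

Let $\varphi$ and $\varphi'$ be elementary functions for $L$ and $\mathcal O^8$ with the same parameters $b$ and $\mathfrak a$. Then $\varphi\otimes\varphi'$ is elementary, and Remark 1.3.3 gives
$$\Phi_{\Lambda\oplus\mathcal O^8}(\tau,(z,z');\varphi\otimes\varphi')=\Phi_\Lambda(\tau,z;\varphi)\,\theta(\tau,z';\varphi').\tag{4.3}$$
The terms independent of $z'$ form a nonzero multiple of $\Phi_\Lambda$, which therefore converges.

By Lemma 3.2.2, the function $\omega(\gamma)\varphi\otimes\omega(\gamma)\varphi'$ is again elementary. So its two factors again share parameters $b$ and $\mathfrak a$, and (4.3) applies to them. The left side of (4.3) satisfies $(J_{n+8})$. The theta function satisfies $(J_8)$ and is not identically zero. Dividing gives $(J_n)$. ∎

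## 5. Modularity in higher codimension

### 5.1. The generating series on the smooth locus

Keep $\mathcal S$ and $L$ as in Section 4, and let $r\ge1$ be arbitrary.

**Construction 5.1.1.** For an elementary $\varphi$ with parameters $(t,b,M)$, set
$$F(\tau;\varphi)=t\sum_{T\in\mathrm{Herm}_r(k)}\psi(\operatorname{tr}bT)\,\mathcal C(M,T)|_{\mathcal S}\;q^T.$$
Here $T$ is viewed as the form $(v,v')\mapsto v'^*Tv$ on $M\subset k^r$. The series is well defined by Lemma 3.2.2.

By Remark 1.3.3, we have $\mathcal C(aM,T)=\mathcal C(M,a^*Ta)$ for $a\in\mathrm{GL}_r(k)$. With the formulas in 3.1.2, this gives an identity of formal series
$$F(\omega(\gamma)\varphi)|_n\gamma=F(\varphi)\qquad(\gamma\in P(\mathbb Q)).\tag{5.1}$$

Write $\tau=\begin{pmatrix}\tau_1&z\\w&\tau_2\end{pmatrix}$, with $\tau_1$ a scalar. For $T_2\in\mathrm{Herm}_{r-1}(k)$, let $F_{T_2}(\varphi)$ be the sum of those terms of $F(\varphi)$ in which $T$ has lower right block $T_2$.

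**Lemma 5.1.2.** *The series $F_{T_2}(\varphi)$ converges absolutely and locally uniformly. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$, we have $F_{T_2}(\omega(\gamma)\varphi)|_n\gamma=F_{T_2}(\varphi)$.*

*Proof.* First suppose that $\varphi=\varphi_1\otimes\varphi_2$, where the factors are elementary in the first variable and in the last $r-1$ variables. Let $(t_2,b_2,M_2)$ be parameters for $\varphi_2$.

Let $X$ run over the connected components of $\mathcal Z(M_2,T_2)_{\mathcal S}$, with maps $\pi_X:X\to\mathcal S$. On $X$, take $\xi=\mathsf z_{M_2}[\mathcal S]|_X$, and let $\Lambda_X\subset V(X)$ be the image of $M_2$. Let $x_2,\dots,x_r\in\Lambda_{X,\mathbb Q}$ be the images of the standard basis vectors. Define $\zeta\in\Lambda_{X,\mathbb C}$ by
$$[\beta,\zeta]=\sum_{j\ge2}\big(z_j\langle\beta,x_j\rangle+w_j\langle x_j,\beta\rangle\big)\qquad(\beta\in\Lambda_{X,\mathbb Q}).$$
The two eigenspaces for $k$ in $\Lambda_{X,\mathbb C}$ are isotropic, and it follows that $Q(\zeta)=\operatorname{tr}(T_2wz)$.

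By Proposition 1.3.1(3),
$$F_{T_2}(\tau;\varphi)=t_2\,\psi(\operatorname{tr}b_2T_2)\,e(\operatorname{tr}T_2\tau_2)\sum_X\pi_{X*}\Phi_{\Lambda_X}(\tau_1,\zeta;\varphi_1).$$
The element $\gamma$ acts on $\varphi_1$ only, and it sends
$$(\tau_1,z,w,\tau_2)\mapsto\Big(\gamma\tau_1,\ \frac z{c\tau_1+d},\ \frac w{c\tau_1+d},\ \tau_2-\frac{c\,wz}{c\tau_1+d}\Big).$$
So in this case the lemma is Proposition 4.1.2.

For general $\varphi$, let $\mathsf H\subset P(\mathbb Q)$ be the Heisenberg group. It is generated by the $\mathbf n(b)$ with $b_{11}=0$ and the $\mathbf m(a)$ with $a=\begin{pmatrix}1&0\\u&1\end{pmatrix}$. It is normalized by $\mathrm{SL}_2$ and preserves the block $T_2$.

Put $M_2=M\cap(0\oplus k^{r-1})$. Since $M/M_2$ is projective, we have $M=\mathfrak a(e_1+u)\oplus M_2$ for some $\mathfrak a$ and some $u\in k^{r-1}$. We can also remove the off-diagonal blocks of $b$ using $\mathsf H$. Hence $\varphi=\omega(h)\varphi'$, with $h\in\mathsf H$ and $\varphi'$ a product as above. Now apply (5.1) to $h$ and to $\gamma h\gamma^{-1}$. ∎

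**5.1.3.** We use the following case of Raum's automatic convergence theorem [Ra, Theorem C], in cogenus $r-1$.

*Let $r\ge2$, and let $\rho$ be a finite dimensional representation of $G(\mathbb Z)$ that is trivial on a congruence subgroup. Let $f=\sum_{T\ge0}c(T)q^T$ be a formal series with coefficients in $\rho$, where the $T$ have bounded denominators. Suppose that:*

1. *$f|_n\gamma=\rho(\gamma)f$ for $\gamma\in P(\mathbb Z)$.*
2. *Each $f_{T_2}$ converges, and $f_{T_2}|_n\gamma=\rho(\gamma)f_{T_2}$ for $\gamma\in\mathrm{SL}_2(\mathbb Z)$.*

*Then $f$ converges to a Hermitian modular form of weight $n$ and type $\rho$ for $\mathrm{SU}(r,r)(\mathbb Z)$.*

**Proposition 5.1.4.** *The series $\sum_T\mathcal C(T)|_{\mathcal S}\,q^T$ is a modular form of weight $n$, level $\Gamma^{(r)}_0(D)$ and character $\chi^n$.*

*Proof.* The orbit $\Omega$ of $\varphi_0$ under $G(\mathbb Z)$ is finite, and a congruence subgroup acts trivially on it. Its elements are elementary by Lemma 3.2.2.

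Apply a linear functional to the vector $(F(\varphi))_{\varphi\in\Omega}$. By (5.1) and Lemma 5.1.2, the result satisfies conditions (1) and (2) of 5.1.3 for the permutation representation on $\Omega$. It is therefore a modular form. For $r=1$, this is already the content of Lemma 5.1.2.

Our series is the component $F(\varphi_0)$. Its level and character are given by Lemma 3.2.3. ∎

### 5.2. Application to the Krämer model

It remains to account for the exceptional divisor. As in [BHKRY] for $r=1$, its contribution is a sum of theta series.

**Lemma 5.2.1.** *For every $r\ge1$, the restriction map*
$$\mathrm{CH}^r(\mathcal M_n)\to\mathrm{CH}^r(\mathcal M_n^\circ)\oplus\bigoplus_s\mathrm{CH}^r(E_s)$$
*is injective.*

*Proof.* For $r\ge n$, the source is zero. Indeed, every closed point lies on a horizontal curve. The normalization of that curve has as its coarse space an open subset of the spectrum of a ring of integers, whose class group is finite.

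Let $r\le n-1$. A class that vanishes on $\mathcal M_n^\circ$ is the pushforward of some $a\in\mathrm{CH}^{r-1}(\mathrm{Exc})$. Its restriction to $E_s$ is $-2h\cdot a|_{E_s}$, where $h$ is the hyperplane class. Multiplication by $h$ is injective on $\mathrm{CH}^{r-1}(\mathbb P^{n-1})$. So if all these restrictions vanish, then $a$ vanishes on a finite étale cover of $\mathrm{Exc}$, and hence $a=0$. ∎

*Proof of Theorem 1.* By Lemma 5.2.1, every linear functional on $\mathrm{CH}^r(\mathcal M_n)$ is a finite sum of functionals that factor through a component of $\mathcal M_n^\circ$ or through some $E_s$. The first kind is covered by Proposition 5.1.4.

On $E_s$, the pair $(A_0,A)$ is constant. So $\mathcal Z(T)_{E_s}$ is a disjoint union of copies of $E_s$, indexed by the $x\in L_s^r$ with $T(x)=T$. By Proposition 1.3.1,
$$\sum_T\mathcal C(T)|_{E_s}\,q^T=c_1(\mathcal N|_{E_s})^r\cdot\sum_{x\in L_s^r}q^{T(x)}.$$
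The lattice $L_s$ is positive definite and self-dual of rank $n$. By 3.1.3 and Lemma 3.2.3, its theta series has weight $n$, level $\Gamma_0^{(r)}(D)$ and character $\chi^n$. This proves modularity.

Finally, the dual of the span of the $\mathcal C(T)$ embeds in a space of modular forms of fixed weight and level. That space is finite dimensional. ∎
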